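\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=28mm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}\newcommand{\PP}{\mathbb P}
\newcommand{\tG}{\widetilde G}\newcommand{\cG}{\check G}
\newcommand{\cK}{\check K}\newcommand{\calS}{\mathcal S}
\newcommand{\calF}{\mathcal F}\newcommand{\calG}{\mathcal G}
\newcommand{\calO}{\mathcal O}\newcommand{\calK}{\mathcal K}
\newcommand{\Bun}{\mathrm{Bun}}\newcommand{\Av}{\mathrm{Av}}
\newcommand{\Wh}{\mathrm{Wh}}\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\Aut}{\mathrm{Aut}}\newcommand{\codim}{\operatorname{codim}}
\newcommand{\im}{\operatorname{Im}}\newcommand{\ep}{\epsilon}
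\newcommand{\br}[2]{\langle#1,#2\rangle}

\begin{document}
\title{Unitarity of Unipotent Representations\\ of Nonlinear Simply Laced Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

This paper proves a version for nonlinear groups of the conjecture of Arthur
and Barbasch--Vogan that special unipotent representations are unitary.

Adams and Trapa \cite{AT} established character multiplicity duality for
nonlinear simply laced groups, with a view to carrying the theory of
\cite{ABV} over to them. For linear groups the chief purpose of that theory
is to predict unitary representations, beginning with those attached to
nilpotent orbits of the dual group. There is an evident prediction for a double
cover. The coroots are doubled, so Arthur's infinitesimal character $h/2$
becomes $h/4$. Our main result says that the prediction is correct.

\begin{theorem}\label{t:main}
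Let $G$ be a noncompact real form of a simple, simply connected, simply laced
complex group, and assume $G$ has a compact Cartan subgroup. Let $\tG$ be its
nonlinear double cover. Let $h\in\mathfrak h^*$ be the neutral element of any
$\mathfrak{sl}_2$-triple in the dual Lie algebra. Then every genuine
irreducible representation of $\tG$ whose annihilator is the maximal ideal
with infinitesimal character $h/4$ is unitary.
\end{theorem}

The theorem applies to the covers of $SU(p,q)$, $Spin(2p,2q)$, $Spin^*(2n)$,
$E_{6(2)}$, $E_{6(-14)}$, and all noncompact forms of $E_7$ and $E_8$. We do
not treat groups of unequal rank, groups with two root lengths, or Arthur
parameters which are not unipotent.

For linear groups Arthur's unitarity conjecture is now a theorem of Adams,
Ionov, Mason-Brown and Vogan \cite{AIMV}. They reduce it to the unipotent
case, which rests on the theta correspondence for classical groups
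\cite{BMSZ2} and on computer calculations for exceptional groups. Among
nonlinear groups, the metaplectic group is covered by \cite{BMSZ2}, and the
unitary dual of the cover of $GL(n,\R)$ is known \cite{Hu}. Small
representations with infinitesimal character $\rho/2$, which belong to the
principal orbit, are studied in \cite{ABPTV} and \cite{Ts}. Davis and
Mason-Brown \cite{DM} prove unitarity for modules over unipotent ideals, also
for nonlinear groups, under hypotheses on the associated variety. Our proof
needs no such hypothesis, no classification of nilpotent orbits, and no
computer.

Here is the idea. We encode a $K$-type as a twisted sheaf on the moduli stack
of bundles for the dual group on the twistor line, the Riemann sphere modulo
the antipodal map. Multiplicities of the $K$-type become Euler characteristics,
and signatures become traces of a rotation of the sphere through the angle
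$\pi$ (Theorem \ref{t:sig}). Usually this trace is complicated, since the
construction involves a marked point. An $\mathfrak{sl}_2$-triple, however,
defines a Whittaker coefficient in which the marked point disappears. The
connected group $SU(2)$ then acts, so the rotation acts trivially, and
signature equals multiplicity.

The role of the twistor line in the Langlands correspondence for real groups
was found by Ben-Zvi and Nadler \cite{BZN}; its bundles are matched with
tempered parameters of linear groups by Chen and Yi \cite{CY}. Twisting by a
gerbe is the usual device of the metaplectic geometric Langlands program. The
deformation to tempered representations is that of \cite{ALTV}, in the Hodge
theoretic form of Davis and Vilonen \cite{DV1,DV2}. The rigidity of genuine
parameters proved in \cite{AT} is used throughout, and Proposition
\ref{p:dual} is a version with signs of the duality of that paper.

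\section{Notation and Parameters}

Let $\Delta$ be the root system, $W$ the Weyl group and $Q$ the root lattice,
in a Euclidean space $A$. Roots have square length $2$ and are identified with
coroots. We record a real infinitesimal character $\lambda$ by $\xi=2\lambda$;
only rational $\xi$ will occur. The \emph{wall} $(\alpha,m)$ is the hyperplane
$\br\xi\alpha=m\in\Z$. It is even or odd according to $m$. Put
$\Delta(\xi)=\{\alpha\mid\br\xi\alpha\in\Z\}$.

Let $K$ be the complexified maximal compact subgroup of $\tG$, and let
$x\in Z(K)$ induce the Cartan involution. Fix a genuine central character
$\chi$; all representations of $\tG$ and $K$ are assumed to have it. The
corresponding weights of a compact Cartan subgroup form a coset
$\xi_0/2-\rho+Q$. By \cite[Section 6]{AT}, $\br{\xi_0}\alpha$ is even for
compact roots and odd for noncompact roots.

For an involution $\theta\in W$ and $\mu\in A^\theta$ consider the affine
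involution $\sigma(y)=2\mu-\theta y$. Its fixed set is
$A^\sigma=\mu+A^{-\theta}$, of dimension $d=d(\sigma)$. Roots are called real,
imaginary or complex with respect to $\theta$. We keep these names on the dual
side.

\begin{definition}
Let $\calS$ be the set of $\sigma$ such that
$A^\sigma=\xi'+\sum\R\beta_i$, where $\xi'\in W(\xi_0+2Q)$ and the $\beta_i$
are orthogonal roots with $\br{\xi'}{\beta_i}$ odd. Let $\calS(\xi)$ be the
set of $\sigma\in\calS$ fixing $\xi$.
\end{definition}

A Weyl chamber $C$ identifies $A$ with the real dual of the abstract Cartan
subalgebra, so $(\xi,C)$ defines a sheaf $\mathcal D_\lambda$ of twisted
differential operators on the flag variety.

\begin{lemma}
The irreducible $K$-equivariant $\lambda$-twisted local systems on $K$-orbits
are parametrized by $\calS(\xi)$. The set $\calS$ is stable under
$W\ltimes2Q$. If $s$ is the reflection in an odd wall which is real for
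$\sigma\in\calS$, or contains $A^\sigma$, then $\sigma s\in\calS$.
\end{lemma}

\begin{proof}
After translating $\lambda$ by $Q$ we may use the regular characters of
\cite{AT}. For $\theta=1$ the parameters are the $\xi\in W(\xi_0+2Q)$. Each
occurs once, because the stabilizer of $\xi_0+2Q$ in $W$ is generated by the
compact reflections. In general $\theta$ is a product of reflections in
orthogonal real roots $\beta_i$. A parameter deforms along $A^\sigma$, and we
move it until all $\br\xi{\beta_i}$ are odd. By \cite[Section 7.3]{AT} the
Cayley transforms in odd real and odd imaginary roots exist, are single
valued, and are inverse to each other. This reduces us to $\theta=1$, and also
gives the last assertion.
\end{proof}

Write $\calO(\sigma,C)$ for the orbit. A \emph{pair} is a set
$\{\alpha,-\theta\alpha\}$ of two complex roots, both positive for $C$. If
there are $P$ pairs and $R$ positive real roots, then
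\begin{equation}\label{e:dim}
\dim\calO(\sigma,C)=P+\tfrac12(R+d)+\text{constant}.
\end{equation}
Call $\sigma$ \emph{regular} if no imaginary root is orthogonal to $\mu$. Call
$(\sigma,C)$ \emph{final} at $\xi$ if $\xi$ is dominant for $C$, $\sigma$ is
regular, and no pair contains a root orthogonal to $\xi$. For regular $\sigma$
such $C$ exist. For dominant $\xi$, the final parameters are those whose
irreducible $\mathcal D_\lambda$-module has nonzero global sections. (Singular
roots are even, so they are never noncompact imaginary and never satisfy the
parity condition.) The standard representation of a final parameter is
irreducible and tempered if $\xi=\mu$. In general its composition factors
other than the Langlands quotient have larger $|\mu|$. A standard
$\mathcal D_\lambda$-module is irreducible if there are no even pairs and no
odd real roots. See \cite{Mi}.

\section{Hodge Filtrations}

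Let $\calK(\xi,C)$ be the Grothendieck group of $K$-equivariant
$\lambda$-twisted complex mixed Hodge modules. Let $t_1,t_2$ be the classes of
the Hodge structures of types $(1,0),(0,1)$, and $q=t_1t_2$. Give each local
system type $(0,0)$, and write $e(\sigma,C)$, $e^*(\sigma,C)$ and
$M(\sigma,C)$ for its perverse $!$, $*$ and intermediate extensions. For
dominant $\xi$, a $K$-type $\tau$, and $\ep=\pm1$ put
\[
\Phi^\ep_\tau(\mathcal M)=\sum_p\ep^p\dim\mathrm{Hom}_K(\tau,\Gr^F_p\Gamma(\mathcal M)).
\]
Let $x_\tau$ be the scalar by which $x$ acts on $\tau$. The following results
are from \cite{DV2}, where nonlinear groups are allowed. See Theorems 1.3, 1.1
and 1.8 there for (a), (b) and (c), and the computation of tempered Hodge
filtrations (Theorem 1.10 and its extensions; compare \cite[Theorem 1.3]{DV1})
for (d).

\begin{theorem}[Davis--Vilonen]\label{t:DV}
(a) $\Phi^\ep_\tau$ is additive on $\calK(\xi,C)$, with $t_1\mapsto\ep$ and
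$t_2\mapsto1$.

(b) Let $f$ be an equation for the boundary of an orbit. For small $\delta>0$,
$\Gr^Fj_!f^{-\delta}\gamma\simeq\Gr^Fj_!\gamma$ and
$\Gr^Fj_*f^{\delta}\gamma\simeq\Gr^Fj_*\gamma$.

(c) An irreducible representation with real infinitesimal character is unitary
if and only if $(-1)^px$ acts on $\Gr^F_p$ by a scalar independent of $p$.

(d) If it is tempered, its lowest $K$-type has Hodge degree $\codim\calO$.
\end{theorem}

\subsection{Intertwining functors}

Let $\alpha$ be simple for $C$, and put $C'=s_\alpha C$ and $y=\br\xi\alpha$.
If $y\in\Z$ let $s$ be the reflection in the wall $(\alpha,y)$. Pullback and
direct image, without shifts, along the variety of Borel subalgebras in
relative position $s_\alpha$ define $T^!,T^*:\calK(\xi,C')\to\calK(\xi,C)$.
The composite of $T^!$ with $T^*$ in the reverse direction is $q$. If $y$ is
even, tensoring with a line bundle gives a map $\iota$ with
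$\iota e(\sigma,C')=e(s\sigma s,C)$. In this case $T^!+\iota$ is integration
over the whole of $\PP^1$, and $T^*=T^!+(1-q)\iota$. Otherwise $T^*=T^!$.

\begin{lemma}\label{l:table}
Write $e(\sigma)=e(\sigma,C)$. Then $-T^*e(\sigma,C')$ is as follows.
\[
\begin{array}{ll}
\alpha\text{ complex},\ \theta\alpha>0&q\,e(\sigma)\\
\alpha\text{ complex},\ \theta\alpha<0,\ y\text{ even}&e(\sigma)+(q-1)e(s\sigma s)\\
\alpha\text{ complex},\ \theta\alpha<0,\ y\notin2\Z&e(\sigma)\\
\alpha\text{ real},\ y\text{ even}&q\,e(\sigma)\\
\alpha\text{ real},\ y\text{ odd}&e(\sigma)+(q-1)e(\sigma s)\\
\alpha\text{ imaginary},\ y\text{ even}&-e(\sigma)\\
\alpha\text{ imaginary},\ y\text{ odd}&-e(\sigma)+e(\sigma s)\\
\alpha\text{ real},\ y\notin\Z&t_1e(\sigma)\text{ or }t_2e(\sigma),
\text{ as $\lfloor y\rfloor$ is even or odd.}
\end{array}
\]
\end{lemma}

\begin{proof}
This is the usual calculation on $\PP^1$; compare \cite{RT,DV1}. For complex
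roots one integrates over $\C$, or over a point and $\C^\times$, and the local
system on $\C^\times$ is trivial just when $y$ is even. An even imaginary root
is compact. For an even real root the integral over $\PP^1$ vanishes. For a
Cayley transform, with $\alpha$ real for $\sigma$, the two formulas have the
shape $Je(\sigma)+j(q-1)e(\sigma s)$ and $-e(\sigma s)+j'e(\sigma)$, with
$j,j'$ nonnegative integers. The relation $T^2=q$ forces $J=j=j'=1$.

In the last case the coefficient is $H^1_c$ of a rank one local system on
$\PP^1$ minus three points, with exponents $(-y\pm1)/4$ and $y/2$. Its type is
determined by the sum of their fractional parts, so it switches whenever $y$
passes an integer. At $y=0$ the type is $(0,0)$. By the left continuity of
$\Gr^Fj_!$ in the exponent $y/2$, it is $(0,1)$ for $-1<y<0$.
\end{proof}

Let $n_1$ (respectively $n_2$) be the number of pairs outside $\Delta(\xi)$
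plus the number of positive real roots outside $\Delta(\xi)$ with
$\lfloor\br\xi\alpha\rfloor$ odd (respectively even). Put
$\hat e=t_1^{-n_1/2}t_2^{-n_2/2}e$, and define $\hat e^*$ with the same
factor. For $y\notin\Z$ the table becomes
$-T\hat e(\sigma,C')=q^{1/2}\hat e(\sigma,C)$. For $y\in\Z$ it holds unchanged
for $\hat e$, as the $n_i$ are the same for all terms. Indeed $s_\alpha$
permutes the positive roots outside $\Delta(\xi)$. For even $y$ it preserves
the parities. For a Cayley transform, two real roots $\beta\ne s_\alpha\beta$
have opposite parities and turn into one pair.

\subsection{A sign}

Let $N(\sigma,\xi)$ be the sum of the following integers. Each set of complex
roots $\{\alpha,-\theta\alpha\}$, both strictly positive on $\xi$, contributes
the number of integers strictly between $0$ and the smaller of their values.
Each real root positive on $\xi$ contributes the number of odd integers
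strictly between $0$ and its value. Let $R_e,R_o$ count the positive real
roots with even and odd integral values. Put
\[
\eta(\sigma)=\exp\bigl(\pi i(2|\mu|^2+d)/8\bigr).
\]
If $s$ is the reflection in an odd real wall $(\alpha,m)$, then
$\eta(\sigma s)/\eta(\sigma)=(-1)^{(m^2-1)/8}$. Finally let $x_\sigma$ be the
scalar by which $x$ acts on the lowest $K$-type of a regular $\sigma$.

\begin{lemma}\label{l:sign}
For final $(\sigma,C)$, the number
$(-1)^{\dim\calO+N}\,i^{n_1}\,x_\sigma\,\eta(\sigma)^{-1}$ depends only on $\xi$
and on $R_e-R_o+d$.
\end{lemma}

\begin{proof}
Put $g(y)=\frac12(\lfloor y\rfloor+\lceil y\rceil)$ and
$u_\alpha=\frac12\bigl(g(\br\xi\alpha)-|\br\mu\alpha|\bigr)$ for $\alpha>0$.
We compute $B=\dim\calO+N-n_1/2$ from \eqref{e:dim}. A pair contributes $g$ of
its smaller value. Since
$\br\xi\alpha+\br\xi{\theta\alpha}=2\br\mu\alpha$ is an integer, this equals
$u_\alpha+u_{-\theta\alpha}$. For the same reason
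$u_\alpha+u_{\theta\alpha}=0$ if $\theta\alpha>0$. A real root contributes
$u_\alpha+\frac14$, with a further $\frac14$ if it is even and $-\frac14$ if it
is odd. Let $\mathfrak l+\mathfrak u$ be the $\theta$-stable parabolic defined
by $\mu$. Up to terms of the permitted kind,
\begin{equation}\label{e:B}
B=-\br\mu{\rho(\mathfrak u)}+\tfrac14(R+d).
\end{equation}

The Levi factor $L$ is quasisplit of equal rank, and has $R+2P_0$ positive
roots, say. It has no factor $SU(k+1,k)$. Such a factor has a root $\alpha$
with $\alpha-\theta\alpha=\beta_i$, and then
$\br{\xi'}\alpha=\frac12\br{\xi'}{\beta_i}$ would not be an integer. The
possible factors are these.
\[
\begin{array}{c|cccccc}
&A_{2k-1}&D_{2k}&D_{2k+1}&E_6&E_7&E_8\\\hline
d&k&2k&2k&4&7&8\\
R&k&2k(2k-1)&2k(2k-1)&12&63&120\\
P_0&k(k-1)&0&2k&12&0&0
\end{array}
\]
In each case $\frac14(R-d)+P_0$ is even, and
$\rho(\mathfrak l)\equiv\frac12\sum\beta_i$ modulo $Q$.

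By \cite{V} the lowest $K$-type comes from a fine $L\cap K$-type. The weights
of the latter take the values $\pm\frac12$ on the metaplectic coroots
$\beta_i$. So after changing the signs of the $\beta_i$, the lowest $K$-type
has a weight
\[
\tfrac12\xi''-\rho'+2\rho(\mathfrak u\cap\mathfrak p),\qquad
\xi''=\mu+\tfrac12\textstyle\sum\beta_i,\quad
\rho'=\rho(\mathfrak u)+\tfrac12\sum\beta_i.
\]
Here $\rho'\in\rho+Q$, and hence $\xi''\in\xi_0+2Q$. On these two cosets the
value of $\frac12\xi''-\rho'$ at $x$ is a constant multiple of
$\exp\pi i(|\xi''|^2/4-\br{\rho'}{\xi''})$: both change by
$(-1)^{\br{\xi_0}\alpha}$ when $\alpha$ is added to $\rho'$, or $2\alpha$ to
$\xi''$. Also $\exp(\pi i|\xi''|^2/4)=\eta(\sigma)$, and
$2\dim(\mathfrak u\cap\mathfrak p)=\dim\mathfrak p-d-R-2P_0$. Therefore
$x_\sigma/\eta(\sigma)$ is a constant multiple of
$\exp\pi i(-\br\mu{\rho(\mathfrak u)}+R/2+P_0)$. By \eqref{e:B} its product
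with $e^{-\pi iB}$ reduces to $\exp\pi i(\frac14(R-d)+P_0)=1$.
\end{proof}

\section{Bundles on the Twistor Line}

\subsection{The gerbe}

The twistor line is the real curve $\PP^1$ with conjugation
$z\mapsto-1/\bar z$. It has an action of $SU(2)$, and its Picard group is
generated by the tangent bundle $\mathcal T$. Let $\cG$ be the split simply
connected group with maximal torus $T=Q\otimes\mathbb G_m$. Twist $\cG$ by the
$T_{\rm ad}$-torsor $\mathcal T^{\xi_0}$, and let $\Bun$ be the real analytic
stack of torsors for the resulting group scheme. It is smooth, its open
substacks of finite type have finitely many points, and $SU(2)$ acts on it.

Topologically our group scheme is a bundle of simply connected simple groups
over $\R\PP^2$. So all torsors are topologically trivial, and the gauge group
is connected, with fundamental group $H^2(\R\PP^2,\pi_3(\cG))=\Z/2$. Its double
cover defines a $\Z/2$-gerbe on $\Bun$. \emph{All sheaves on $\Bun$ are twisted
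by this gerbe.} In particular each $\Aut(E)$ has a double cover, which acts
genuinely on stalks. The preimage of $Z(\cG)(\R)$ is central, and we fix a
genuine character $\check\chi$ of it.

A \emph{toral bundle} is a point $E$ of $\Bun$ with a maximal torus in its
automorphism group scheme, identified over $\C$ with $T$ by a reduction of
structure group. Conjugation acts on $Q$ by some $\theta\in W$, and the root
line bundles have degrees $\br{2\mu}\alpha$ for some $\mu\in A^\theta$. The
corresponding $\sigma$ is the \emph{type} of $E$. Write $T_E\subset\Aut(E)$ for
the real sections of the torus.

The torus defines an apartment in the building at $z=0$. We identify it with
$A$, placing $E$ at the origin. A rational $y\in A$ defines a parahoric bundle
$E_y$, by modifying $E$ at $0$ and at the conjugate point $\infty$.
Conjugation takes an affine root $a$ to $-a\circ\sigma$. Hence
\begin{equation}\label{e:coh}
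\begin{aligned}
&a\text{ contributes to }H^0(\mathrm{ad}\,E_y)\iff a(y)\ge0\ge a(\sigma y),\\
&a\text{ contributes to }H^1(\mathrm{ad}\,E_y)\iff a(y)<0<a(\sigma y).
\end{aligned}
\end{equation}
The $SL_2$ of an imaginary wall containing $A^\sigma$ has real form $SL(2,\R)$,
with split torus. The $SL_2$ of a real wall $(\alpha,m)$ has compact torus. Its
real form alternates between $SU(2)$ and $SL(2,\R)$ as $m$ varies, because of
the sign in $-1/\bar z$.

\begin{lemma}\label{l:gerbe}
(a) The orbit of the origin under the $SL_2$ of a wall $(\alpha,m)$ is a sphere
in $\Bun$ on which the gerbe has class $m$ modulo $2$.

(b) If the group of a real wall $(\alpha,0)$ is $SL(2,\R)$, then its double
cover is nontrivial.
\end{lemma}

\begin{proof}
The sphere in (a) has degree $|m|$ in the affine Grassmannian, whose $\pi_2$ is
$\pi_3(\cG)$. For (b), a root $SL_2$ generates $\pi_3(\cG)$, so we may take
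$\cG=SL_2$. Up to homotopy the gauge group is then the special unitary group
of $\C\oplus\Lambda$, where $\Lambda$ is the complexified orientation line of
$\R\PP^2$. The loop $\mathrm{diag}(z,z^{-1})$ clutches to a bundle on
$S^2\times\R\PP^2$ with $c_2=[S^2]\times c_1(\Lambda)\ne0$.
\end{proof}

A \emph{coefficient} for $E$ is an irreducible genuine representation of the
component group of $\widetilde T_E$ with central character $\check\chi$. If
one exists, then by (b) the even real walls have group $SU(2)$ and the odd
ones have group $SL(2,\R)$.

\begin{lemma}\label{l:unique}
For $\sigma\in\calS$ there is, up to isomorphism, exactly one toral bundle with
coefficient $(E_\sigma,\rho_\sigma)$ of type $\sigma$.
\end{lemma}

\begin{proof}
Let $\sigma'=\sigma s$ for an odd real wall $(\alpha,m)$. Its group $SL(2,\R)$
acts on a sphere of flags, with a circle and two discs as orbits. The circle
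gives a toral bundle $E'$ of type $\sigma'$. The centers $b_\pm$ of the discs
give toral bundles of type $\sigma$, and every one with a coefficient arises in
this way. Let $Z$ be the component group of $\widetilde T_{E'}$, and $Z^+$ the
subgroup preserving each disc. The cover splits over the group of rotations
fixing $b_\pm$, and this gives a lift $k_\pm\in Z^+$ of $\alpha(-1)$. We have
$k_-=-k_+$ by Lemma \ref{l:gerbe}(a). The coefficients at $b_\pm$ are the
irreducible representations of $Z^+$ with $k_\pm=1$ and central character
$\check\chi$. If $Z=Z^+$, a coefficient for $E'$ satisfies exactly one of the
two conditions. Otherwise $Z$ exchanges the $b_\pm$ and the $k_\pm$, and the
coefficients for $E'$ are induced from those at $b_+$. In either case we get a
bijection between the objects of types $\sigma$ and $\sigma'$.

So assume $A^\sigma$ is a point. Then $E$ is a torsor under a split torus and
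is determined by its degree. Also $T_E=Q\otimes\R^\times$. Lifts of $t\in T_E$
and $\alpha(-1)$ commute if and only if $\alpha(t)>0$. For odd $\alpha$ we have
just seen this. For even $\alpha$ it holds because the cover of $SL(2,\R)$ is
metaplectic, by Lemma \ref{l:gerbe}. The component group is thus a Heisenberg
group whose center is the preimage of $Z(\cG)(\R)$, and the lemma follows.
\end{proof}

\subsection{The rotation}

Let $k_t\in SO(2)\subset SU(2)$ be the rotation matrix of angle $t$, and
$r=k_{\pi/2}$. We let $r$ act on the gerbe by transport along the path $k_t$.
Since $r(z)=-1/z$ preserves $\{0,\infty\}$, it also acts on parahoric bundles.
It acts antiholomorphically on the flags at $0$, through $z\mapsto\bar z$.

The action of $SU(2)$ lifts uniquely to a toral bundle, and $r$ then acts on
the apartment by $\theta$. The groups $SU(2)$ of the real walls through the
origin generate a connected compact subgroup of $\Aut(E_\sigma)$. It contains
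a representative of $\theta=\prod s_{\beta_i}$. Let $r_\sigma$ be the product
of $r$ with this representative, lifted to the gerbe along a path. It has the
following properties.

\smallskip\noindent
(i) It fixes the apartment pointwise, and is well defined up to
$\widetilde T_E^{\,0}$.

\noindent
(ii) It lies in the identity component of the group of lifts of the $k_t$
$(t\in\R)$ to $E_\sigma$ and the gerbe.

\noindent
(iii) It centralizes the component group of $\widetilde T_E$.

\smallskip\noindent
Put $R_\sigma=\eta(\sigma)r_\sigma$.

\begin{lemma}\label{l:phase}
Suppose the imaginary wall $(\alpha,m)$ contains $A^{\sigma'}$. On the sphere of
flags, $r_{\sigma'}$ fixes the real circle if $m$ is even, and a circle through
$b_\pm$ if $m$ is odd. In the odd case let $\sigma=\sigma's$. Then transport
along the fixed circle carries $R_{\sigma'}$ to $R_\sigma$.
\end{lemma}

\begin{proof}
We may assume $m\ge0$. The root vector of the wall is the weight zero section
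of $\mathcal O(2m)$, on which $r$ acts by $(-1)^m$. This proves the first
assertion.

Let $m$ be odd. The groups of the real roots of $\sigma'$ commute with our
$SL_2$, and act on the whole family of bundles. So does the connected center of
its Levi subgroup. We may therefore assume $\cG=SL_2$. The family deforms
$\mathcal O(m)\oplus\mathcal O(-m)$ to the extension
$\mathcal O(-m)\to\mathcal O^2\to\mathcal O(m)$ given by $(z_0^m,z_1^m)$. Define
$\psi:SU(2)\to SU(2)$ by replacing the first column $(z_0,z_1)$ with the unit
vector along $(z_0^m,z_1^m)$. In the trivialization given by the extension, the
action of $k_t$ on the split bundle is $\psi(k_tg)\psi(g)^{-1}$. The path
defining $r_\sigma$ is the constant matrix $k_t$. These agree at $t=\pi/2$.
So the two lifts differ by the class of the loop of gauge transformations
\[
B_t(g)=k_t^{-1}\psi(k_tg)\psi(g)^{-1},\qquad0\le t\le\pi/2.
\]
On $SO(2)$, which lies over the equator, $\psi$ is $r$-equivariantly homotopic
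to the identity. So we may deform $B$ to be trivial on the equator. It becomes
a map $S^1\times S^2\to SU(2)$, and we need its degree modulo $2$.

The loop $0\le t\le2\pi$ has four times this degree. It compares two circle
actions on a bundle over a hemisphere, which agree on the boundary and have
weights $\pm m$ and $\pm1$ at the pole. Glue the two copies. The degree is the
integral of the equivariant $c_2$ of the glued bundle. The tangent weight is
$2$, so by localization this is $\pm(m^2-1)/2$. Hence the lifts differ by
$(-1)^{(m^2-1)/8}=\eta(\sigma')/\eta(\sigma)$.
\end{proof}

\section{Duality}

For an alcove $a$ consider bundles equipped with an Iwahori modification at $0$
in relative position $a$. This stack maps smoothly to $\Bun$, and is a bundle of
affine spaces over the stack of Iwahori bundles. The gerbe therefore descends
to the latter. A complex $F$ on $\Bun$ has a \emph{Hecke transform} $F_a$,
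defined by pullback and direct image with proper supports. If $a'$ is obtained
from $a$ by crossing a wall away from the origin, then $F_{a'}=T^!F_a$. The
operators $T^!,T^*,\iota$ are defined as before. By Lemma \ref{l:gerbe}(a),
$\iota$ exists exactly for even walls, and the same relations hold.

Fix $\xi$ and $\sigma\in\calS(\xi)$. By \eqref{e:coh} the parahoric bundle
$(E_\sigma)_\xi$ is rigid. Its automorphism group $H$ is a real form of the
reductive group $\cG_\xi$ with roots $\Delta(\xi)$. The Cartan involution of
$H$ acts on the roots by $-\theta$. Call two elements of $\calS(\xi)$
\emph{linked} if their parahoric bundles at $\xi$ are isomorphic. The trace of
the Cartan involution on the Lie algebra is $2(R_e-R_o+d)-\dim A$, so
$R_e-R_o+d$ is constant on a linkage class.

Let $\mathcal B$ be the flag variety of $\cG_\xi$. Then $H\backslash\mathcal B$
is open in the stack of Iwahori bundles. A chamber $C$ gives the alcove
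containing $\xi-\delta\rho_C$ for small $\delta>0$, and so a gerbe on
$H\backslash\mathcal B$. On the simply connected derived group this gerbe
amounts to a double cover and a half-integral twist, whose integral roots are
the even ones. Let $\cK$ be the complexification of a maximal compact subgroup
$\cK_c$ of $H$. By the Matsuki correspondence \cite{MUV}, averaging over
$H/\cK_c$ gives two equivalences
\[
\Av_*,\Av_!:D^b_{\cK}(\mathcal B)\longrightarrow D^b_H(\mathcal B),
\]
and likewise on partial flag varieties. (The proof in \cite{MUV} uses only the
geometry of the orbits, and is unaffected by the twist.) They commute with
$T^!$ and $T^*$. Suppose $b\in\mathcal B$ is fixed by a real torus stable under
the Cartan involution. The two orbits through $b$ are then transverse, and
\begin{equation}\label{e:stalk}
\calF_b\simeq i_b^!(\Av_*\calF\otimes\omega_{\mathcal B}),
\end{equation}
where $\omega$ is the dualizing complex.

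If $\xi$ is dominant for $C$, the Hecke transform of $F$ is pulled back from the
partial flag variety $X_\xi$ defined by $\xi$. We write it as
$\Av_*\calF_\xi$.

Now fix $\ep=\pm1$. Specialize $t_1=\ep v$ and $t_2=v$, taking $\sqrt\ep=1$ or
$-i$. The pair $(\sigma,C)$ defines a point $b\in\mathcal B$ as above. For a
$\cK$-equivariant complex $\calF$ of twisted mixed Hodge modules, with an
isomorphism $\varphi:r^*\calF\simeq\calF$ preserving weights, put
\[
p(\sigma,C)(\calF)=\frac1{\dim\rho_\sigma}\sum_{j,w}(-1)^jv^w\,
\mathrm{tr}\bigl(R_\sigma^{(1-\ep)/2},\ \Gr^W_wH^j(\calF_b)^{\rho_\sigma}\bigr).
\]
The superscript $\rho_\sigma$ denotes the isotypic part, and $\varphi$ is
ignored if $\ep=1$. Note that $H^2_c(\C)$ contributes $q$ in both cases. Define
$p^!$ in the same way, using the $!$-restriction to the orbit of $b$. At $v=1$
these functionals make sense without weights.

\begin{lemma}\label{l:dualtable}
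Let $\alpha$ be simple for $C$, with $y=\br\xi\alpha$ a nonnegative integer.
Then $p(\sigma,C')\circ T^!$ is given by the table of Lemma \ref{l:table}, with
$p$ in place of $e$. If $y$ is even, then
\begin{equation}\label{e:iota}
p(\sigma,C')\circ\iota=p(s\sigma s,C).
\end{equation}
\end{lemma}

\begin{proof}
Let $b,b'\in\PP^1$ be the flags for $C,C'$. We begin with \eqref{e:iota}. If
$\alpha$ is real or imaginary, then $b$ and $b'$ are joined by an arc which is
fixed by $r_\sigma$ and lies in one orbit. (Use Lemma \ref{l:phase} in the
imaginary case.) The identity follows.

Suppose $\alpha$ is complex. Both sides are traces on the stalk at $b'$. The
left side uses the operator $R_\sigma$ formed with the origin $0$, and the right
side the one formed with the origin $s(0)\in2Q$. The two gerbes are identified
along the sphere of Lemma \ref{l:gerbe}(a). This depends only on the apartment,
and not on $\xi$ or $C$. By Lemma \ref{l:unique} the two isotypic parts are the
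same, and by (iii) the operators differ there by a scalar. By Lemma
\ref{l:phase}, applied with each origin, this scalar is unchanged under Cayley
transforms of $\sigma$. Some $\beta_i$ has $\br\alpha{\beta_i}=\pm1$, so one of
the points of $\xi'+\Z\beta_i$ lies on the wall $(\alpha,y)$. We reach this
point by Cayley transforms. There $\alpha$ is imaginary, so the scalar is $1$.

For the table we must compute the trace on $R\Gamma_c(\PP^1-b',\calF)$. If
$\alpha$ is complex with $\theta\alpha>0$, or real and even, this affine line
lies in one orbit. If $\alpha$ is complex with $\theta\alpha<0$, it consists of
$b$ and a $\C^\times$ in the orbit of $b'$. For odd $y$ the monodromy on
$\C^\times$ is $-1$. For even $y$ it is trivial, and we use \eqref{e:iota}. If
$\alpha$ is imaginary and even, then the points $b_\pm$ carry no local systems,
by Lemma \ref{l:gerbe}(b). So the integral over $\PP^1$ vanishes, and
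$T^!=-\iota$.

Finally let $\alpha$ be odd, real for $\sigma$ and imaginary for $\sigma s$. At
$\sigma$ the affine line consists of $b$ and the open orbit $\C^\times$. By the
proof of Lemma \ref{l:unique}, the part of $\rho_{\sigma s}$ with trivial
monodromy around $b$ is $\rho_\sigma$. With Lemma \ref{l:phase} this gives
$p(\sigma)+(q-1)p(\sigma s)$. At $\sigma s$ the answer is a combination of
$p(\sigma)$ and $p(\sigma s)$. Testing on sheaves supported at $b_\pm$, the
coefficient of $p(\sigma)$ is $1$. The intermediate extension from the open
orbit is a sum of sheaves which are smooth at one of $b_\pm$ and have monodromy
$-1$ at the other. Its integral over $\PP^1-b'$ vanishes, so the other
coefficient is $-1$.
\end{proof}

Define $\Psi^\ep$, from the specialization of $\calK(\xi,C)$ to functionals, by
$\Psi^\ep(\hat e(\sigma,C))=p(\sigma,C)$. Let $L_\sigma$ be the simple perverse
sheaf attached to the orbit of $b$ and to $\rho_\sigma$. It is stable under
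$r$.

\begin{proposition}\label{p:dual}
(a) $\Psi^\ep(\hat e^*(\sigma,C))=p^!(\sigma,C)$.

(b) On a simple perverse sheaf $(L,\varphi)$, the value of
$\Psi^\ep(M(\sigma,C))$ is a nonzero monomial in $v$ if $L\simeq L_\sigma$, and
is zero otherwise.
\end{proposition}

\begin{proof}
The codimension of the $\cK$-orbit of $b$ is $R_o$ plus the number of pairs in
$\Delta(\xi)$. By \eqref{e:dim} it differs from
$\dim\calO-\frac12(n_1+n_2)$ by a constant on each linkage class.

Define $\Psi'$ by the formula in (a). By Lemmas \ref{l:table} and
\ref{l:dualtable}, at walls of $\Delta(\xi)$ the map $\Psi^\ep$ carries
$-T^*,-T^!$ to the transposes of $T^!,T^*$. Applying Verdier duality to both
lemmas, and using the preceding paragraph, we see that $\Psi'$ does so too. At
the other walls $\hat e$ and $\hat e^*$ are both multiplied by $q^{1/2}$. So
the kernel of $\Psi^\ep-\Psi'$, taken for all $C$, is stable under all the
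intertwining operators.

We show by induction on $\dim\calO$ that it contains $e(\sigma,C)$. If a simple
root is complex with $\theta\alpha<0$, or real and odd, the table expresses
$e(\sigma,C)$ in terms of smaller orbits. If there is no such complex root,
then there are no pairs, and the real roots are spanned by simple roots.
Crossing real walls which are not odd multiplies $e$ by units. So we can again
reduce the dimension, unless there are no odd real roots. In that case
$e=e^*$, and the $\cK$-orbit is open, so $p=p^!$. This proves (a).

For (b), normalize $M$ and $L$ to have weight $0$. Expand $M$ in the basis $e$
and use the weight bounds on stalks for both $M$ and $L$. After removing a
fixed power of $v$, the value lies in $\C[v^{-1}]$, and its constant term is
nonzero exactly when $L\simeq L_\sigma$. By (a) and the bounds on costalks it
also lies in $\C[v]$.
\end{proof}

From now on $v=1$. If $\xi$ is dominant and $M(\sigma,C)$ has no global
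sections, then it is pulled back along a singular simple root. Lemma
\ref{l:dualtable} and (b), for generic $q$, show that $L_\sigma$ is not. So
\begin{equation}\label{e:kill}
\Psi^\ep(M)(\calF_\xi)=0\quad\text{if }\Gamma(M)=0.
\end{equation}

\section{Signatures}

Let $F=j_*\mathcal L$, where $\mathcal L$ is a local system on one point of
$\Bun$. The rotations $k_t$ preserve each point, so transport along $t$ makes
$F$ equivariant for them. In particular we get $r^*F\simeq F$, and similar
isomorphisms for the Hecke transforms. A \emph{test class} is a rational linear
combination of such sheaves $F$.

\begin{theorem}\label{t:sig}
Fix a dominant $\xi$ and a final parameter $(\sigma,C)$. There are nonzero
constants $c^\pm$ with the following property. For each $K$-type $\tau$ there
is a test class $F$ such that, for $M=M(\sigma,C)$,
\[
\Phi^{+1}_\tau(M)=c^+\Psi^{+1}(M)(\calF_\xi),\qquad
x_\tau\Phi^{-1}_\tau(M)=c^-\Psi^{-1}(M)(\calF_\xi).
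\]
\end{theorem}

For the proof we let $\sigma$ and $\xi$ vary. Let $\kappa(\sigma,\xi)$ be the
number of walls strictly separating $0$ from $\xi$, minus $N(\sigma,\xi)$. For
final $(\sigma,C)$ put
\begin{align*}
I^\ep(\sigma,\xi)&=\ep^{\codim\calO}(x_\tau/x_\sigma)^{(1-\ep)/2}\,\Phi^\ep_\tau(e(\sigma,C)),\\
J^\ep(\sigma,\xi)&=\ep^{\kappa}\,\eta(\sigma)^{-(1-\ep)/2}\,p(\sigma,C)(\calF_\xi).
\end{align*}
Define $I^\ep_*$ and $J^\ep_*$ in the same way from $e^*$ and $p^!$. For
$\xi=\mu+t\nu$ with $\nu\in A^{-\theta}$ and $t\ge0$, write
$\xi^\pm=\xi\pm\delta\nu$ with $\delta>0$ small. We use $\xi^-$ only if $t>0$.

\begin{lemma}\label{l:cont}
These numbers do not depend on $C$. We have
$I^\ep(\sigma,\xi^-)=I^\ep(\sigma,\xi)$ and
$I^\ep(\sigma,\xi^+)=I^\ep_*(\sigma,\xi)$, and the same holds for $J$.
\end{lemma}

\begin{proof}
At a singular wall, global sections kill the image of $T^!+\iota$. Hence
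$\Phi^\ep_\tau(e)$ and $\ep^{\dim\calO}\Phi^\ep_\tau(e^*)$ are the same for all
$C$ making $\xi$ dominant. Also $\dim\calO$ is the same for all final $C$. Take
$C$ final at $\xi^\pm$. For the minus sign it is final at $\xi$ too. Boundary
equations give the directions $\phi-\theta\phi$ with $\phi$ regular dominant.
By Theorem \ref{t:DV}(b), $\Gr^F$ is locally constant where the standard
$\mathcal D$-module is irreducible. These directions and $\nu$ are positive on
all pairs and all positive odd real roots, so they point into the same region
of irreducibility. The assertion for $I$ now follows from Theorem
\ref{t:DV}(b).

For final $C$ the $\cK$-orbit of $b$ is open in the preimage of its image in
$X_\xi$, so we may compute $p$ and $p^!$ on $X_\xi$. By \eqref{e:stalk}, the
value of $p$ on a Hecke transform depends only on $\sigma$ and the alcove. So
the value at $\xi^\pm$ is the trace on $R\Gamma_c(U^\pm,\calF_\xi)$, where
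$U^\pm$ is the cell through $b$ given by the roots of $\Delta(\xi)$ with
$\br\xi\alpha>0$ and $\pm\br\nu\alpha>0$.

For the roots of $U^-$ we have $\br\xi{\theta\alpha}>0$. So $U^-$ lies in the
orbit of $b$, and the trace is $\ep^{\dim U^-}p$. Here $N$ is unchanged. The cell
$U^+$ is transverse to the orbit, and is contracted to $b$ by a cocharacter of
$\cK$ along $\nu$. So the trace is $\ep^{\dim U^+-c}p^!$, where $c$ is the
codimension of the orbit. Since $c=N(\sigma,\xi^+)-N(\sigma,\xi)$, in both cases
the exponent is the change in $\kappa$.
\end{proof}

\begin{lemma}\label{l:temp}
For regular $\sigma$ we have $I^{-1}(\sigma,\mu)=I^{+1}(\sigma,\mu)$ and
$J^{-1}(\sigma,\mu)=J^{+1}(\sigma,\mu)$. By the choice of a test class, the
latter numbers can be given arbitrary rational values on any finite set of
$W$-orbits of regular $\sigma$.
\end{lemma}

\begin{proof}
Tempered representations are unitary, so Theorem \ref{t:DV}(c) and (d) give
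the first identity.

At $\xi=\mu$, the real cocharacter $2\mu$ contracts the big cell of $X_\xi$ to
$b$. It also contracts the affine bundle of Hecke modifications over this cell
to $E_\sigma$. For a contracted space the costalk is the cohomology with compact
supports. So by \eqref{e:stalk} the stalk of $\calF_\xi$ at $b$ is the costalk
of $F\otimes\omega_{\Bun}$ at $E_\sigma$, tensored with $H^*_c(\C^\kappa)$. By
(ii), $r_\sigma$ acts trivially on this costalk. This gives the second
identity.

Since $\sigma$ is regular, $T_{E_\sigma}$ is a fundamental Cartan subgroup of
the reductive part of $\Aut(E_\sigma)$. So the bundle $E_\sigma$ determines the
orbit $W\sigma$ among regular elements. Also the component group of
$\widetilde T_{E_\sigma}$ injects into that of $\widetilde{\Aut}(E_\sigma)$.
Inducing $\rho_\sigma$, twisted by the orientation character, we get a local
system $\mathcal L$ such that $J$ is nonzero for $j_*\mathcal L$ on $W\sigma$
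only.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:sig}]
Work in a ball about the origin containing the given $\xi$. Only finitely many
$A^\sigma$ meet it. By Lemma \ref{l:temp} choose $F$ with $I^\ep=J^\ep$ at all
the points $(\sigma,\mu)$ in the ball. We claim $I^\ep=J^\ep$ throughout the
ball.

By Lemma \ref{l:sign} there are constants $c^\ep$, depending only on $\xi$ and
the linkage class, such that $I^\ep(\sigma,\xi)=J^\ep(\sigma,\xi)$ if and only
if the functional
\[
D=x_\tau^{(1-\ep)/2}\Phi^\ep_\tau-c^\ep\Psi^\ep(\,\cdot\,)(\calF_\xi)
\]
vanishes on $e(\sigma,C)$. By Proposition \ref{p:dual}, the changes of basis
between $e$, $e^*$ and $M$ respect linkage, and $I^\ep_*=J^\ep_*$ if and only if
$D$ vanishes on $e^*(\sigma,C)$. By \eqref{e:kill}, $D$ vanishes on simple
modules without global sections.

Argue by descending induction on $|\mu|$. By the induction hypothesis and
triangularity, $D$ vanishes on all final simple modules with larger $|\mu|$.
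Hence it vanishes on $e^*(\sigma,C)-e(\sigma,C)$. By Lemma \ref{l:cont} the
equality $I^\ep=J^\ep$ therefore passes from $\xi^-$ to $\xi$ to $\xi^+$. Both
sides are constant between walls, so it propagates along each ray from $\mu$.
This proves the claim. Thus $D=0$, which is the theorem.
\end{proof}

\section{Whittaker Coefficients}

Now let $\xi=h/2$, and write $X=X_\xi$ and $n=\dim X$. The
$\mathfrak{sl}_2$-triple lies in the Lie algebra of $\cG_\xi$, and its nilpotent
orbit $\mathbb O$ there is even. So the moment map $T^*X\to\overline{\mathbb O}$
is an isomorphism over $\mathbb O$.

Suppose $(e,h_e,f)$ is a triple in the real Lie algebra of $H$, with
$e\in\mathbb O$. Let $b\in X$ be its parabolic, and $U$ the opposite unipotent
radical. We identify $U$ with the big cell through $b$. Pairing with $e$ gives
a character $\psi:U\to\C$ defined over $\R$. For $\calG\in D^b_H(X)$ put
\[
\Wh_e(\calG)=R\Gamma_c(\{\im\psi\le0\},\calG),\qquad
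m^\pm(\calG)=R\Gamma_{\{\pm\im\psi\ge0\}}(U,\calG).
\]
Since $h_e$ contracts $U$ to $b$, we may compute $m^\pm$ in the stalk at $b$.
Near the covectors $\pm d\im\psi$ the moment map is an isomorphism. So the
conormal variety of the $H$-orbits is smooth there, and coincides with the
conormal bundle of $U(\R)$. Thus $m^\pm(\calG)$ are the microlocal stalks at
these covectors \cite[Section 7.5]{KS}. By Verdier duality,
\begin{equation}\label{e:Wh}
\Wh_e(\calG)=m^-(\mathbb D\calG)^*\simeq m^+(\calG)[-n].
\end{equation}

\begin{proposition}\label{p:rot}
There is a lift of $r$ preserving $(b,\psi)$ which acts on
$\Wh_e(\Av_*\calF_\xi)$ by a sign independent of $F=j_*\mathcal L$.
\end{proposition}

\begin{proof}
Choose a real maximal torus of $H$ whose Lie algebra contains $h_e$. In its
apartment take as origin the vertex $\xi-h_e/2$, which lies in the direction
$b$. We get a toral bundle $E$. As $h_e$ is real, $\theta\xi=\xi$, so the root
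line bundles of $E$ have degrees $\br{2\xi}\alpha$. Let $\mathcal U$ be the
unipotent group scheme formed from those of degree at most $-2$. Then
$Y=H^1(\mathcal U)$ is a real manifold with an $SU(2)$-equivariant map to
$\Bun$. The character $\psi$ gives a homomorphism from $\mathcal U$ to the
canonical bundle. Since $H^1$ of the canonical bundle is $\R$, we get an
$SU(2)$-invariant function $\phi$ on $Y$.

Let $Z$ be the space of Hecke modifications over the big cell. By base change,
$\Wh_e(\Av_*\calF_\xi)$ is the cohomology with compact supports of $F$ on
$\{\im\psi\le0\}\subset Z$. Now $Z$ is the space of principal parts at $0$ of
the parahoric modification $\mathcal U_\xi$ of $\mathcal U$. By \eqref{e:coh},
$H^0(\mathcal U_\xi)=U(\R)$, while $H^1(\mathcal U_\xi)$ and $H^0(\mathcal U)$ are
trivial. So $Y=U(\R)\backslash Z$. The function $\phi$ is the sum of the
residues at $0$ and $\infty$, which, suitably normalized, is $\im\psi$.

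Up to a shift and the orientation line of $U(\R)$, our complex is therefore
$R\Gamma_c(\{\phi\le0\},F)$. All the $k_t$ act on this set and on $F$. So
$r=k_{\pi/2}$ acts trivially on the cohomology.
\end{proof}

\begin{proposition}\label{p:exact}
If $\calF$ is perverse, $\Wh_e(\Av_*\calF)$ is concentrated in degree $n$.
\end{proposition}

Whittaker coefficients are known to be exact microlocal stalks in geometric
Langlands theory, by work of F{\ae}rgeman--Raskin and Nadler--Taylor. The
functor $S$ below is studied for linear groups in \cite{Ch}.

\begin{proof}
\emph{Step 1: $m^\pm(\Av_*\calF)$ lies in degrees $\ge0$.} Let
$V=\cG_\xi/\cK$, of dimension $k$. It contains $D=H/\cK_c$ as a totally real
submanifold of dimension $k$. Spread $\calF$ out to an equivariant perverse
sheaf $\widetilde\calF$ on $V\times X$. Let $\mathcal P_!,\mathcal P_*$ be its two
direct images under $1\times\psi:V\times U\to V\times\C$. Since $D\times X$ is
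transverse to the $\cG_\xi$-orbits,
\begin{equation}\label{e:loc}
m^\pm(\Av_*\calF)=R\Gamma_{D\times\{\pm\im\ge0\}}(V\times\C,\mathcal P_*).
\end{equation}

The character $\psi$ is nontrivial on the stabilizer in $U$ of any point outside
the big cell. Otherwise some covector there would have moment in
$e+\mathfrak u^\perp$. By the Slodowy slice this set meets
$\overline{\mathbb O}$ in $U\cdot e$, which lies over the big cell. It follows
that the $!$ and $*$ extensions to $X\times\C$ of the constant sheaf on the
graph of $\psi$ differ by a complex which is constant along $\C$. The sheaf
$\widetilde\calF$ is locally a product over $X$, so the same is true of
$\mathcal P_!$ and $\mathcal P_*$. By Artin vanishing, $\mathcal P_*$ is perverse
modulo such complexes. These do not contribute to \eqref{e:loc}.

So we may replace $\mathcal P_*$ by
$R\mathcal Hom_{\mathcal D}(\mathcal M,\mathcal O)[k+1]$ with $\mathcal M$
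holonomic. The complex $R\Gamma_{D\times\C}\mathcal O$ is concentrated in degree
$k$, where it is the sheaf of hyperfunctions with a holomorphic parameter
\cite{SKK}. So \eqref{e:loc} lies in degrees $\ge-1$. In degree $-1$ it
consists of hyperfunction solutions supported in $D\times\{\pm\im\ge0\}$, and
these vanish by unique continuation in the parameter.

By \eqref{e:Wh} and $\mathbb D\Av_!=\Av_*\mathbb D[k]$, we conclude that
\begin{equation}\label{e:bounds}
\Wh_e(\Av_*\calF)\in D^{\ge n},\qquad\Wh_e(\Av_!\calF)\in D^{\le k}.
\end{equation}

\emph{Step 2.} Put $S=\Av_!^{-1}\Av_*[-k]$. By \eqref{e:bounds} it is enough to
show that $S\calF$ lies in perverse degrees $\le n$. Pull $\calF$ back to a
perverse sheaf on $\mathcal B$. Let $b_0$ be in the closed $H$-orbit, which is
contained in the open $\cK$-orbit. Let $b_1$ be opposite to $b_0$ for a maximally
split torus. For any complex $\calF'$ we have
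\begin{equation}\label{e:S}
(S\calF')_{b_0}\simeq(\Av_*\calF')_{b_0}\simeq(T^*_{w_0}\calF')_{b_1}.
\end{equation}
The first isomorphism holds because $D$ is contractible. For the second, the
inverse of $T^*_{w_0}$ is $T^!_{w_0}[2\dim\mathcal B]$. So the middle term is the
shifted cohomology with compact supports of $\Av_*T^*_{w_0}\calF'$ on the big
cell through $b_1$. The split torus contracts this cell onto a cell in the
orbit of $b_1$. So we get the shifted costalk at $b_1$, and \eqref{e:stalk}
applies.

The functors $I_w=T^*_w[\ell(w)]$ are right exact and commute with $S$. Also
$T^*_{w_0}I_w=I_{w_0ww_0}T^*_{w_0}$. Since $\calF$ comes from $X$, the complex
$T^*_{w_0}\calF$ lies in perverse degrees $\le n$. By \eqref{e:S} each
$I_wS\calF$ lies in perverse degrees $\le n$ on the open orbit. For a nonzero
perverse sheaf $L$, some ${}^pH^0(I_wL)$ has full support \cite{BB}. Applying
this to the top cohomology of $S\calF$ finishes the proof.
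\end{proof}

\section{Proof of the Main Theorem}

Let $\xi=h/2$ be dominant for $C$. Let $M=M(\sigma,C)$ be the localization of a
genuine irreducible representation with maximal annihilator. By Theorem
\ref{t:sig} and Proposition \ref{p:dual}(b), $L_\sigma$ occurs in some
$\calF_\xi$. So it comes from $X$.

\begin{lemma}\label{l:large}
There is a real $e\in\mathbb O$ with $\Wh_e(\Av_*L_\sigma)\ne0$.
\end{lemma}

\begin{proof}
We first argue as in \cite[Chapter 27]{ABV}. Both sides have the same integral
Weyl group $W(\lambda)$, generated by the even roots. Order its two-sided cells
so that Lusztig's function $a$ increases. Tensoring with the sign character
reverses this order. Suppose the annihilator of an irreducible module belongs
to the cell $\mathbf c$. Then its Gelfand--Kirillov dimension is the number of
positive roots minus $a(\mathbf c)$, and the representation it generates under
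coherent continuation involves only cells $\ge\mathbf c$ \cite{BV,BMSZ1}. Let
$\mathbf c_0$ be the cell of the longest element of the stabilizer of
$\lambda$. Thus $a(\mathbf c_0)$ is the number of singular positive roots. The
maximal ideal belongs to $\mathbf c_0\otimes\mathrm{sgn}$ \cite[Section 5]{BV}.

At $q=1$ the intertwining operators give coherent continuation. By Lemma
\ref{l:dualtable}, $\Psi^{+1}$ is a pairing which transforms by the sign
character. It is nonzero on $(M,L_\sigma)$. So the cell $\mathbf c$ of
$L_\sigma$ satisfies $\mathbf c\le\mathbf c_0$, and the module corresponding to
$L_\sigma$ has Gelfand--Kirillov dimension at least $n$. Hence the singular
support of $L_\sigma$ meets the preimage of $\mathbb O$.

The complement of this preimage is closed, conic and $\cG_\xi$-stable. So
averaging preserves the property of having singular support in it. The inverse
of $\Av_*$ is an averaging functor. Therefore the singular support of
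$\Av_*L_\sigma$ also meets the preimage of $\mathbb O$. Such a covector is
conormal to an $H$-orbit, so it is $(b,d\im\psi)$ for a real $e$. Now apply
\eqref{e:Wh}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
Choose $e$ as in Lemma \ref{l:large}, and fix
$\varphi:r^*L_\sigma\simeq L_\sigma$. Let $F=j_*\mathcal L$. Suppose
$(L_\sigma,u\varphi)$, with $u\in\C^\times$, is an $r$-equivariant subquotient of
a perverse cohomology sheaf of $\calF_\xi$. By Proposition \ref{p:exact}, the
nonzero space $H^n\Wh_e(\Av_*L_\sigma)$ is an equivariant subquotient of the
cohomology of $\Wh_e(\Av_*\calF_\xi)$. By Proposition \ref{p:rot}, $u\varphi$
acts on it by a fixed sign. So only one value of $u$ can occur, for all $F$
together. By Proposition \ref{p:dual}(b),
$\Psi^{-1}(M)(\calF_\xi)$ is therefore a fixed multiple of
$\Psi^{+1}(M)(\calF_\xi)$, for all test classes.

Theorem \ref{t:sig} now gives a constant $c$ such that, for all $K$-types
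$\tau$,
\[
\sum_p(-1)^px_\tau\dim\mathrm{Hom}_K(\tau,\Gr^F_p\Gamma(M))
=c\,\dim\mathrm{Hom}_K(\tau,\Gamma(M)).
\]
A lowest $K$-type has multiplicity one, so $|c|=1$. Hence no cancellation occurs
on the left, and $(-1)^px$ acts on every $\Gr^F_p\Gamma(M)$ by $c$. By Theorem
\ref{t:DV}(c), $\Gamma(M)$ is unitary.
\end{proof}

\section{Example: $SL(2,\R)$}

This case gives a check on the signs. Identify $\xi$ with $\br\xi\alpha$. Then
$\calS$ consists of the whole line, for the principal series, and the odd
integers $m$, for the discrete series. By Lemma \ref{l:dualtable}, crossing an
even wall multiplies $p$ by $q=-1$. By Lemma \ref{l:phase} the wall $m>0$
contributes $(-1)^{(m^2-1)/8}$. So at that wall $J^{-1}$ changes by
\[
-2\,(-1)^{(m-1)/2}(-1)^{(m^2-1)/8}
\]
times its value on the discrete series. For $m=1,3,5,7$ this is $-2,-2,2,2$.

Directly, take the principal series with $K$-types $\frac12+2\Z$. At these four
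points the invariant form changes sign on the $K$-types $\le-\frac32$, then
$\ge\frac52$, then $\le-\frac72$, then $\ge\frac92$. This gives the same four
numbers. The representations in Theorem \ref{t:main} are the two genuine
principal series with infinitesimal character $0$, and the four halves of the
oscillator representations.

\end{document}
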